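\documentclass[a4paper,11pt]{article}
\usepackage{enumerate}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\parskip \medskipamount

\title{The Graham-Pollak Problem in Every Even Uniformity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\maketitle
\begin{abstract}
Write $f_r(n)$ for the size of a smallest partition of the complete $r$-graph on $n$ vertices into complete $r$-partite $r$-graphs. We prove that $f_{2k}(n)=\big(2/\binom{2k}{k}+o(1)\big)\binom{n}{k}$ for every fixed $k$. Thus Alon's lower bound of 1986 is asymptotically sharp for all even $r$. For odd $r$ we show that it is sharp up to a factor of $2r-3$. In particular, the coefficient of $\binom{n}{\lfloor r/2\rfloor}$ decays as $2^{-r+O(\log r)}$.
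\end{abstract}

\emph{Keywords: }Hypergraph, Decomposition, Graham-Pollak, Odd cover

\section{Introduction}

A classical theorem of Graham and Pollak~\cite{graham1,graham2} says that it takes exactly $n-1$ complete bipartite graphs to partition the edges of $K_n$. Aharoni and Linial (see~\cite{alon}) asked what happens for hypergraphs: what is the least number $f_r(n)$ of complete $r$-partite $r$-graphs that partition the edges of the complete $r$-graph $K_n^{(r)}$?

Alon~\cite{alon} proved that $f_3(n)=n-2$, and found the order of magnitude for every fixed $r$. With $k=\lfloor r/2\rfloor$, his bounds are
\begin{equation}\label{eq_alon}
\left(\frac{2}{\binom{2k}{k}}+o(1)\right)\binom{n}{k}\le f_r(n)\le \binom{n}{k}.
\end{equation}
For the upper bound, order the vertices and group the $r$-sets according to their even-numbered vertices. So the problem is to find the constant
$$c_r=\limsup_{n\to\infty} f_r(n)\Big/\binom{n}{\lfloor r/2\rfloor}.$$

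Lower-order terms were improved by Cioab\u{a}, K\"undgen and Verstra\"ete~\cite{cioaba1} and by Cioab\u{a} and Tait~\cite{cioaba2}. The first change in the constant is due to Leader, Mili\'cevi\'c and Tan~\cite{lmt}, who showed that $c_r\le \frac{14}{15}$ for even $r\ge4$. Leader and Tan~\cite{lt} went on to show that $c_r=O\big(r(14/15)^{r/4}\big)$ and that $c_r<1$ for odd $r\ge 295$, and they asked for the value of $c_4$ and the rate of decay of $c_r$. Babu and Vishwanathan~\cite{bv} lowered $295$ to $113$. Most recently, Babu~\cite{babu} obtained $c_4\le\frac{11}{12}$ and $c_r=O\big(r(11/12)^{r/4}\big)$, with $c_r<1$ for odd $r\ge 65$. For large $r$, this leaves $c_r$ somewhere between about $0.5^r$ and $0.98^r$.

In this paper we find $c_r$ for every even $r$. It turns out that the lower bound in \eqref{eq_alon} is the truth: we prove (Theorem~\ref{thm_main}) that
$$f_{2k}(n)=\left(\frac{2}{\binom{2k}{k}}+o(1)\right)\binom nk$$
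for each fixed $k$. For odd $r$ we do not find the exact constant, but we show that $c_{r-1}\le c_r\le (2r-3)c_{r-1}$. Hence $c_r=2^{-r+O(\log r)}$ for all $r$, and $c_r<1$ for every odd $r\ge 9$. The method also gives the asymptotics for partitioning $E(K_n)^k$ into products of complete bipartite graphs, answering a question from~\cite{lmt}, and for odd covers of $K_n^{(2k)}$.

Here is the idea. The parts of a complete $2k$-partite $2k$-graph can be split into two halves in $\frac12\binom{2k}{k}$ ways, and this is the source of Alon's constant. To match his bound, a typical piece of our partition has to do a separate job for each of these splits. So we superimpose $\frac12\binom{2k}{k}$ pieces, living on different vertex sets, by merging their parts. This creates many unwanted edges, which take vertices from more than one of the original pieces. We arrange that no unwanted edge is covered twice, and that the gaps between them can be filled at negligible cost. The plan of forming several products at once and then correcting the cross terms cheaply is borrowed from Pan's trilinear aggregation for matrix multiplication~\cite{pan}, although in a partition we are of course not allowed to subtract. The use of products of complete graphs comes from~\cite{lmt}, and the division of the vertices into many classes comes from~\cite{lt}.

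The paper is organised as follows. Section~\ref{sec2} reduces the problem to one about slightly enlarged products of complete graphs. Section~\ref{sec3} contains two simple facts about matrices, which will control the unwanted edges. In Section~\ref{sec4} we give the construction and prove the main theorem, and in Section~\ref{sec5} we treat odd $r$. We end in Section~\ref{sec6} with the two further applications and some open problems.

We identify a hypergraph with its edge set. A \emph{box} is a (possibly empty) complete $r$-partite $r$-graph, and the \emph{cost} $f(H)$ of an $r$-graph $H$ is the least number of boxes that partition it. Deleting vertices or taking a blow-up does not increase the cost. A graph whose edges all meet some set of $s$ vertices has cost at most $s$, as we may use stars. For hypergraphs on disjoint vertex sets we write $H\times H'=\{X\cup X':X\in H,\,X'\in H'\}$, so that $f(H\times H')\le f(H)f(H')$. We will often use the fact that if $F'_t\subset F_t$ for each $t$ then there is a disjoint union
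\begin{equation}\label{eq_diff}
\prod_{t=1}^{l}F_t\setminus\prod_{t=1}^{l}F'_t=\bigcup_{t=1}^{l}F'_1\times\dots\times F'_{t-1}\times(F_t\setminus F'_t)\times F_{t+1}\times\dots\times F_l.
\end{equation}

\section{Products of complete graphs}\label{sec2}

Fix $k\ge2$. Let $V$ be a set of $n=LmM$ vertices. We divide $V$ into $L$ \emph{zones} $U_1,\dots,U_L$, and each zone into $m$ \emph{classes} of size $M$.

A \emph{cell} is the family of all $r$-sets having prescribed intersection sizes $d_1,d_2,\dots$ with the classes. The classes \emph{of} the cell are those with $d_i>0$. The cell is \emph{even} if every $d_i$ is even, and \emph{spread} if every $d_i$ is at most $1$. By the upper bound in \eqref{eq_alon}, a cell $\cC$ satisfies
\begin{equation}\label{eq_cell}
f(\cC)\le M^{\sum_i\lfloor d_i/2\rfloor}.
\end{equation}
So for $r=2k$ an even cell costs at most $M^k$, and any other cell costs at most $M^{k-1}$.

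For a $k$-set $\alpha\subset[L]$, put $U_\alpha=\bigcup_{i\in\alpha}U_i$, and let $K_\alpha$ consist of the $2k$-sets with two vertices in $U_i$ for each $i\in\alpha$. This is a product of $k$ complete graphs. We will allow ourselves to add some cells to it. A \emph{$k$-system} is a family of $2k$-graphs $H_\alpha$, one for each $k$-set $\alpha\subset[L]$, such that
\begin{enumerate}[(a)]
\item $H_\alpha$ is the union of $K_\alpha$ and some spread cells whose classes lie in $U_\alpha$;
\item if $\alpha\ne\alpha'$ then a cell of $H_\alpha\setminus K_\alpha$ and a cell of $H_{\alpha'}\setminus K_{\alpha'}$ have at most $k$ classes in common.
\end{enumerate}
The $H_\alpha$ are then pairwise disjoint, by (b) and because no edge of $K_{\alpha'}$ lies inside $U_\alpha$ for $\alpha\neq\alpha'$.

Let us say that $\rho$ is \emph{attainable} for $k$ if the following holds for all $L\ge k$ and $\varepsilon>0$: whenever $m$ is sufficiently large, and $M$ is sufficiently large in terms of $m$, there is a $k$-system with $f(H_\alpha)\le(\rho+\varepsilon)(mM)^k$ for all $\alpha$.

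\begin{proposition}\label{prop_reduce}
If $\rho$ is attainable for $k$ then $c_{2k}\le\rho$.
\end{proposition}
\begin{proof}
Take a $k$-system as above. The $2k$-sets outside all the $H_\alpha$ form a union of cells. An even cell is given by a multiset of $k$ classes, and it lies in some $K_\alpha$ unless two of these come from the same zone. So at most $L^{k-1}m^k$ even cells remain. By \eqref{eq_cell}, as $M\to\infty$ we have
\begin{align*}
f_{2k}(n)&\le\binom Lk(\rho+\varepsilon)(mM)^k+L^{k-1}m^kM^k+O(M^{k-1})\\
&\le\left(\rho+\varepsilon+\frac{k!}{L}+o(1)\right)\binom nk.
\end{align*}
Since $f_{2k}$ is increasing, the last bound holds also when $n$ is not a multiple of $Lm$. Now let $L\to\infty$ and $\varepsilon\to0$.
\end{proof}

The expensive part of $K_\alpha$ consists of its $m^k$ even cells. These correspond to the \emph{transversals} of $\alpha$, meaning the choices of one class from each zone in $U_\alpha$. We will deal with many of them at once. A \emph{bundle} of size $B$ for $\alpha$ is a sequence of $B$ transversals of $\alpha$, no two of which share a class.

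\begin{proposition}\label{prop_pack}
Fix $L$, $B$ and $\delta>0$. For all sufficiently large $m$ there is a collection of bundles of size $B$ (for the various $\alpha$) such that no transversal is used in two bundles, any two bundles have at most $k$ classes in common, and each $\alpha$ has at most $\delta m^k$ unused transversals.
\end{proposition}
\begin{proof}
Take a maximal collection with the first two properties. It has $O(m^k)$ bundles. If some $\alpha$ has more than $\delta m^k$ unused transversals, then there are at least $\delta^Bm^{kB}$ sequences of $B$ of them. Only $O(m^{kB-1})$ of these sequences repeat a class. Of the others, only $O(m^k\cdot m^{kB-k-1})$ have $k+1$ classes in common with a bundle in the collection. So for large $m$ we could add a further bundle, a contradiction.
\end{proof}

\section{Splits and matrices}\label{sec3}

Our boxes will be indexed by long lists of variables. If some variable affects only one part of a box, then the boxes obtained by changing that variable merge into a single box. Each of the two propositions in this section provides such a variable.

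We call the elements of $[2k]$ \emph{positions}. A \emph{split} $\sigma$ is a partition of the positions into two \emph{sides} of size $k$. We write the sides as $a_1<\dots<a_k$ and $b_1<\dots<b_k$, where $a_1=1$; the split in question will be clear from the context. Fix a non-empty set $\cS$ of splits, and put $R=|\cS|$. For the main theorem, $\cS$ will consist of all $\frac12\binom{2k}{k}$ splits.

For a position $p$, let $J_p$ be the set of pairs $(p,\varphi)$, where $\varphi:\cS\to[2k]$ is a function such that $p$ and $\varphi(\sigma)$ are on opposite sides of $\sigma$ for every $\sigma\in\cS$. Put $J=\bigcup_pJ_p$. The \emph{$\sigma$-ends} of $j=(p,\varphi)$ are the positions $p$ and $\varphi(\sigma)$.

\begin{proposition}\label{prop_split}
Suppose that $\sigma_1,\dots,\sigma_{2k}\in\cS$ are not all equal. Then there are a position $p_0$ and an element $j\in J_{p_0}$ such that, for every $p\ne p_0$, the position $p$ is not a $\sigma_p$-end of $j$.
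\end{proposition}
\begin{proof}
Call a side of $\sigma$ \emph{full} if $\sigma_p=\sigma$ for every $p$ in that side. Two different full sides would be disjoint, and so would be the two sides of one split, making all the $\sigma_p$ equal. Hence, among all the splits, there is at most one full side. Choose $p_0$ in this side if it exists, and arbitrarily otherwise.

For each $\sigma$, the side not containing $p_0$ is not full, so it has a position $\varphi(\sigma)$ with $\sigma_{\varphi(\sigma)}\ne\sigma$. Take $j=(p_0,\varphi)$. If $p\ne p_0$ were a $\sigma_p$-end of $j$ then we would have $\varphi(\sigma_p)=p$, contrary to the choice of $\varphi$.
\end{proof}

Let $N$ be a positive integer and let $A=[N]^{2k^{R-1}}$; note that $|A|\ge N$. Given $\sigma\in\cS$ and $u,t\in[k]$, exactly $2k^{R-1}$ elements $j\in J$ have $\sigma$-ends $b_u$ and $a_t$. So for $x\in[N]^J$ we may define a $k\times k$ matrix $\mu^\sigma(x)$ over $A$, whose $(u,t)$ entry lists the corresponding $x_j$ in some fixed order. The map $\mu^\sigma:[N]^J\to A^{k\times k}$ is a bijection. Row $t$ of $\mu^\sigma(x)$ lists the $x_j$ for which $b_t$ is a $\sigma$-end of $j$, and column $t$ lists those for which $a_t$ is a $\sigma$-end of $j$.

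Now let $T\ge2$, and call the elements of $[T]$ \emph{types}. Let $\Gamma$ be the set of all sequences $\gamma=(\gamma^1,\dots,\gamma^{2T-1})$ of $k\times k$ matrices over $A$. For a type $e$ and for $t\in[k]$, define
$$\pi_{e,t}:\Gamma\to A^{k(2T-1)}$$
as follows: transpose $\gamma^e$, leave the other matrices alone, and read off row $t$ of every matrix. We say that $\pi_{e,t}$ \emph{sees} the entries that it reads. For each $e$, every entry is seen by exactly one of $\pi_{e,1},\dots,\pi_{e,k}$.

\begin{proposition}\label{prop_types}
Let $e_t\le e'_t$ be types, for $1\le t\le k$. If the pairs $(e_t,e'_t)$ are not all equal, then some entry is seen by at most one of the $2k$ maps $\pi_{e_t,t}$, $\pi_{e'_t,t}$, counted with multiplicity.
\end{proposition}
\begin{proof}
Let $n_t(i)$ be the number of times that $i$ occurs in the pair $(e_t,e_t')$. There are $i$, $u$ and $t$ with $n_u(i)>n_t(i)$. The $(u,t)$ entry of $\gamma^i$ is seen just by $\pi_{i,t}$ and by the $\pi_{e,u}$ with $e\ne i$. So it is seen $n_t(i)+2-n_u(i)\le1$ times.
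\end{proof}

\section{Decomposing \texorpdfstring{$K_n^{(2k)}$}{the complete 2k-graph}}\label{sec4}

In this section we show that $1/R$ is attainable. Given $L$ and $\varepsilon$, we will choose $T$ and $\delta$ first, then $m$, then $N$, and finally a large prime $q$. All $O(\cdot)$ terms below are as $q\to\infty$ with the other parameters fixed. For now we assume that
$$M=|A|^{k(2T-1)}q^2,\qquad\text{so that}\qquad M^k=|\Gamma|q^{2k}.$$
Identify each class with $A^{k(2T-1)}\times\F_q^2$. Thus a vertex has an \emph{address} in $A^{k(2T-1)}$ and a \emph{point} in $\F_q^2$. The $q^2$ vertices of a class that have a given address form a \emph{plane}. For $s\in\F_q$, let $G_s$ be the graph on $\F_q^2$ in which two distinct points are adjacent if the line through them has slope $s$. In particular, points adjacent in $G_0$ have the same second coordinate. The complement $\overline{G_s}$ is a complete $q$-partite graph.

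Take bundles of size $RT$ as in Proposition~\ref{prop_pack}. Each $\alpha$ is treated separately, so we fix $\alpha$, relabel its zones as $U_1,\dots,U_k$, and consider only the bundles for $\alpha$. There are at most $m^k/(RT)$ of these. Within a bundle we label the transversals as
$$(V_{\sigma,e,1},\dots,V_{\sigma,e,k}),\qquad \sigma\in\cS,\ e\in[T],$$
where $V_{\sigma,e,t}\subset U_t$. We say that $V_{\sigma,e,t}$ has split $\sigma$ and type $e$ in this bundle.

\medskip\noindent\textbf{Patches.}
Assign distinct non-zero slopes $s\in\F_q$ to all the triples $(\cB,\sigma,\gamma)$, where $\cB$ is a bundle, $\sigma\in\cS$ and $\gamma\in\Gamma$. This is possible when $q$ is large. Given such a triple, let $P_t$ be the union, over all types $e$, of the plane of $V_{\sigma,e,t}$ with address $\pi_{e,t}(\gamma)$. The \emph{patch} of the triple consists of the $2k$-sets with two vertices in each $P_t$, where the points of these two vertices are adjacent in $G_s$ for $t=1$, and in $G_0$ for $t\ge2$.

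The patches lie in $K_\alpha$. They are pairwise disjoint, since the two vertices in $U_1$ determine $s$. Each patch is a product of $k$ blow-ups of graphs on $q^2$ vertices, so it costs at most $q^{2k}$. Hence the patches of one bundle cost at most $RM^k$ in total.

\medskip\noindent\textbf{Shared boxes.}
Fix a bundle and a type $h\ge2$. We will define $M^k$ boxes, each of which serves all $R$ splits at once. They are indexed by
$$\Omega=\Omega_1\times\dots\times\Omega_{2k},\qquad\text{where}\qquad\Omega_p=[N]^{J_p}\times A^{k(T-1)}\times\F_q.$$
We write the components of $\omega\in\Omega$ as $\omega_p=\big((x_j)_{j\in J_p},z_p,y_p\big)$, so that the $x_j$ together form an element $x\in[N]^J$.

Each split $\sigma$ reads $\omega$ in its own way, as a sequence $\gamma\in\Gamma$ together with points $w_1,\dots,w_k$:
\begin{itemize}
\item the matrix $\gamma^h$ is $\mu^\sigma(x)$;
\item the $t$th rows of the $T-1$ matrices $\gamma^i$ with $i\in[T]\setminus\{h\}$ are listed by $z_{a_t}$;
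\item the $t$th rows of the $T-1$ matrices $\gamma^i$ with $i>T$ are listed by $z_{b_t}$;
\item the point $w_t$ is $(y_{a_t},y_{b_t})$.
\end{itemize}
For each $\sigma$ this is a bijection from $\Omega$ to $\Gamma\times(\F_q^2)^k$. In particular $|\Omega|=M^k$.

To each class $C=V_{\sigma,e,t}$ with $e\le h$ we assign a position $p(C)$ and a set $S(C,\omega)\subset C$. With $\gamma,w_1,\dots,w_k$ as read by $\sigma$, the set $S(C,\omega)$ consists of the vertices whose address is $\pi_{e,t}(\gamma)$ and whose point is as follows.
\begin{center}
\begin{tabular}{l|c|l}
 & $p(C)$ & point\\ \hline
$e=h$ & $a_t$ & $w_t$\\
$e<h$ and $t=1$ & $b_1$ & $w_1$\\
$e<h$ and $t\ge2$ & $b_t$ & any neighbour of $w_t$ in $G_0$
\end{tabular}
\end{center}
The \emph{shared box} indexed by $\omega$ has as its $p$th part the union of the sets $S(C,\omega)$ with $p(C)=p$. Letting $h$ vary, we obtain $(T-1)M^k$ shared boxes for each bundle.

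We need two properties of this construction. Keep $h$ fixed, and let $C=V_{\sigma,e,t}$ and $p=p(C)$.
\begin{enumerate}[(i)]
\item There is a map $\lambda_C:C\to\Omega_p$ such that $\lambda_C(v)=\omega_p$ whenever $v\in S(C,\omega)$.
\item The set $S(C,\omega)$ does not depend on $x_j$ unless $p$ is a $\sigma$-end of $j$.
\end{enumerate}
Indeed, $x$ enters only through $\gamma^h$. The address $\pi_{e,t}(\gamma)$ contains column $t$ of $\gamma^h$ if $e=h$, and row $t$ of $\gamma^h$ if $e<h$. In either case it lists exactly those $x_j$ for which $p$ is a $\sigma$-end of $j$, which proves (ii). These include all the $x_j$ with $j\in J_p$. In addition, if $e=h$ then the address contains $z_{a_t}$ and the point has first coordinate $y_{a_t}$, while if $e<h$ then the address contains $z_{b_t}$ and the point has second coordinate $y_{b_t}$. Reading off these data gives the map in (i).

\begin{proposition}\label{prop_disjoint}
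The shared boxes are disjoint from each other and from the patches.
\end{proposition}
\begin{proof}
An edge of a shared box meets $2k$ different classes of its bundle. As $2k>k$, these classes determine the bundle. They also determine $h$, as the largest of their types, because position $1$ is only given to classes of type $h$. The positions of the classes are now known, and so by (i) the edge determines every $\omega_p$.

If the edge were also in a patch, then this patch would belong to the same bundle, and so all $2k$ classes would have the same split. The two vertices of the edge in $U_1$ would then be those in positions $a_1$ and $b_1$. But these have the same point, which does not happen in a patch.
\end{proof}

Let $H_\alpha$ be the union of $K_\alpha$ and all the cells that meet a shared box. Each added cell is spread and has all its classes in one bundle for $\alpha$, so by Proposition~\ref{prop_pack} the $H_\alpha$ form a $k$-system. For a cell $\cC\subset H_\alpha$, write $\cC^*$ for the set of edges of $\cC$ that are not covered by a patch or a shared box. It remains to bound the costs of the sets $\cC^*$.

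We call a cell \emph{mixed} if it meets a shared box and its classes do not all have the same split in the bundle of that box.

\begin{proposition}\label{prop_mixed}
If $\cC$ is a mixed cell then $f(\cC^*)\le 2kM^k/N$.
\end{proposition}
\begin{proof}
As in the previous proof, $\cC$ determines the bundle and $h$, and it meets no patch. Let $C_p$ be its class in position $p$, and let $\sigma_p$ be the split of $C_p$. The covered part of $\cC$ is the union over $\omega\in\Omega$ of the boxes $\prod_pS(C_p,\omega)$.

Take $p_0$ and $j$ from Proposition~\ref{prop_split}. Divide $\Omega$ into $M^k/N$ groups, putting two elements in the same group if they differ only in $x_j$. Each group is a product $\Theta=\prod_p\Theta_p$ with $\Theta_p\subset\Omega_p$, and the corresponding boxes $\prod_p\lambda_{C_p}^{-1}(\Theta_p)$ partition $\cC$. By (i), the covered part of such a box is $\bigcup_{\omega\in\Theta}\prod_pS(C_p,\omega)$. By (ii), only the factor with $p=p_0$ changes as $\omega$ runs over $\Theta$, so this union is a single sub-box. By \eqref{eq_diff}, the rest of the box costs at most $2k$.
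\end{proof}

\begin{proposition}\label{prop_rest}
Let $\cC$ be a cell of $H_\alpha$ that is not mixed. If the classes of $\cC$ form an unused transversal then $f(\cC^*)\le kM^k+O(q^{2k-1})$. Otherwise
$$f(\cC^*)\le\kappa M^k/N+O(q^{2k-1}),$$
where $\kappa$ does not depend on $N$ or $q$.
\end{proposition}
\begin{proof}
Since $\cC$ is not mixed, it lies in $K_\alpha$. Divide it into \emph{subcells} according to the intersection sizes with the planes. The number of subcells does not depend on $q$. Each subcell has the form $D=F_1\times\dots\times F_k$, where $F_t$ is either the complete graph on a plane in $U_t$ or the complete bipartite graph between two planes in $U_t$. Every subgraph of $F_t$ costs at most $q^2$.

For a graph $G$ on $\F_q^2$, let $F_t[G]$ consist of the edges of $F_t$ whose ends have points adjacent in $G$. Let $F_1^{=}$ consist of the edges of $F_1$ whose ends have the same point, and put
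$$Q=F_2[G_0]\times\dots\times F_k[G_0].$$
By \eqref{eq_diff}, for any $F'\subset F_1$ we have the crude bound
\begin{equation}\label{eq_crude}
f\big(D\setminus(F'\times Q)\big)\le kq^{2k}.
\end{equation}

Let us describe the covered edges. A \emph{pattern} for $\cC$ consists of a bundle $\cB$, a split $\sigma$ and types $e_t\le e'_t$ such that, for each $t$, the edges of $\cC$ have one vertex in $V_{\sigma,e_t,t}$ and another in $V_{\sigma,e'_t,t}$. It is \emph{constant} if the pairs $(e_t,e'_t)$ are all equal. Given a pattern and $\gamma\in\Gamma$, let $D(\gamma)$ be the subcell in which these vertices have addresses $\pi_{e_t,t}(\gamma)$ and $\pi_{e'_t,t}(\gamma)$. Every covered edge of $\cC$ arises from a pattern in one of two ways.
\begin{itemize}
\item The patch of $(\cB,\sigma,\gamma)$, with slope $s$, meets $\cC$ in exactly the subset $F_1[G_s]\times Q$ of $D(\gamma)$.
\item If there is an $h$ with $e_t<e'_t=h$ for all $t$, then the shared boxes of $\cB$ cover exactly the subset $F_1^=\times Q$ of each $D(\gamma)$. This is because $\omega\mapsto(\gamma,w_1,\dots,w_k)$ is a bijection. If there is no such $h$ then they miss $\cC$.
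\end{itemize}
So the covered part of any subcell has the form $F'\times Q$, and \eqref{eq_crude} applies to the rest of that subcell. Also, a subcell that is not even and has no covered edge costs at most $q^{2k-2}$, by \eqref{eq_cell} applied to planes. Such subcells contribute only to the error term, and we ignore them from now on.

\emph{Case 1: $\cC$ has exactly $k$ classes.} These form a transversal. Every pattern has $e_t=e_t'$ for all $t$, so only the $|\Gamma|$ even subcells have covered edges. If the transversal is unused then we are done by \eqref{eq_crude}.

If it is used then there is exactly one constant pattern, and for this pattern $D(\gamma)$ runs once through the even subcells. In any other pattern every entry is seen an even number of times, so by Proposition~\ref{prop_types} some entry is not seen at all. Such a pattern therefore has at most $|\Gamma|/N$ distinct subcells $D(\gamma)$, and by \eqref{eq_crude} their uncovered parts cost at most $kM^k/N$ in total. The number of patterns does not depend on $N$ or $q$.

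In each remaining even subcell, the covered part is $F_1[G_s]\times F_2[G_0]\times\dots\times F_k[G_0]$ for a single $s$. Here each $F_t$ is a complete graph. So every product on the right of \eqref{eq_diff} has a complete $q$-partite factor, and the uncovered part costs at most $kq^{2k-1}$.

\emph{Case 2: $\cC$ has more than $k$ classes.} Now no subcell is even, and there is at most one pattern. We may assume that there is one, and we need only consider the subcells $D(\gamma)$. If some entry is not seen, then there are at most $|\Gamma|/N$ of these and we are done by \eqref{eq_crude}. So suppose that every entry is seen, in which case the $D(\gamma)$ are distinct.

Let $F^\circ$ be empty if $\cC$ meets the shared boxes, and let $F^\circ=F_1^=$ otherwise. The uncovered part of $D(\gamma)$ is the disjoint union of
$$Y(\gamma)=F_1[\overline{G_s}]\times Q\qquad\text{and}\qquad Z(\gamma)=D(\gamma)\setminus\big((F_1\setminus F^\circ)\times Q\big),$$
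where $s$ is the slope of $(\cB,\sigma,\gamma)$. The graph $F_1[\overline{G_s}]$ is a blow-up of a graph on at most $2q$ vertices, so $f(Y(\gamma))=O(q^{2k-1})$.

Suppose that the pattern is constant. As $\cC$ has more than $k$ classes, we have $e_t<e_t'$ for all $t$. So $\cC$ meets the shared boxes, and $F_1$ is complete bipartite. Hence $Z(\gamma)=F_1\times\big((F_2\times\dots\times F_k)\setminus Q\big)$, which costs $O(q^{2k-2})$ by \eqref{eq_diff}.

Suppose finally that the pattern is not constant. By Proposition~\ref{prop_types}, some entry is seen exactly once. Changing this entry changes the address in just one class, and this class contains just one vertex of each edge of $\cC$. Moreover, $Z(\gamma)$ is cut out of $D(\gamma)$ by a condition on the points that does not involve $\gamma$. So the union of the $|A|$ sets $Z(\gamma)$ obtained by changing this entry is a blow-up of any one of them, and it costs at most $kq^{2k}$ by \eqref{eq_crude}. Thus all the $Z(\gamma)$ together cost at most $kq^{2k}|\Gamma|/|A|\le kM^k/N$.
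\end{proof}

We can now add up the costs.

\begin{proposition}\label{prop_attain}
The number $1/R$ is attainable for $k$.
\end{proposition}
\begin{proof}
The patches and shared boxes of a bundle cost at most $(R+T-1)M^k$. The number of cells does not depend on $N$ or $q$. So Propositions~\ref{prop_disjoint}, \ref{prop_mixed} and~\ref{prop_rest} give
\begin{align*}
f(H_\alpha)&\le\frac{m^k}{RT}(R+T-1)M^k+\delta m^k\cdot kM^k+\frac{\kappa'M^k}{N}+O(q^{2k-1})\\
&\le\left(\frac1R+\frac1T+k\delta+\frac{\kappa'}{N}+O(1/q)\right)(mM)^k,
\end{align*}
where $\kappa'$ does not depend on $N$ or $q$. Choose $T$ and $\delta$ with $1/T+k\delta<\varepsilon/4$, let $m$ be any integer large enough for Proposition~\ref{prop_pack}, and choose $N$ with $\kappa'/N<\varepsilon/4$. Then $f(H_\alpha)\le(1/R+3\varepsilon/4)(mM)^k$ for all large primes $q$.

For a general large $M$, take the least prime $q$ with $|A|^{k(2T-1)}q^2\ge M$, carry out the construction, and delete the surplus vertices from each class. The ratio of consecutive primes tends to $1$, so this loses only a factor of $1+o(1)$.
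\end{proof}

Taking $\cS$ to be the set of all splits, Propositions~\ref{prop_reduce} and~\ref{prop_attain} give $c_{2k}\le2/\binom{2k}{k}$ for $k\ge2$. Together with \eqref{eq_alon}, this proves our main result.

\begin{thm}\label{thm_main}
For every fixed $k\ge1$,
$$f_{2k}(n)=\left(\frac{2}{\binom{2k}{k}}+o(1)\right)\binom nk.$$
\end{thm}

\section{Decomposing \texorpdfstring{$K_n^{(2k+1)}$}{the complete (2k+1)-graph}}\label{sec5}

For odd $r$ the expensive cells have intersection sizes $2,\dots,2,1$ or $2,\dots,2,3$. Following Leader and Tan~\cite{lt}, we treat these two kinds separately. The new point to check is that the spread cells of our systems do not cause overlaps.

\begin{thm}\label{thm_odd}
For every $k\ge3$ we have $c_{2k}\le c_{2k+1}\le c_{2k}+kc_{2k-2}=(4k-1)c_{2k}$.
\end{thm}
\begin{proof}
The first inequality and the final equality follow from \eqref{eq_alon} and Theorem~\ref{thm_main}. For the upper bound, use Proposition~\ref{prop_attain} to find a $k$-system $(H_\alpha)$ and a $(k-1)$-system $(H'_\beta)$, on the same zones and classes, with
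$$f(H_\alpha)\le(c_{2k}+\varepsilon)(mM)^k,\qquad f(H'_\beta)\le(c_{2k-2}+\varepsilon)(mM)^{k-1}.$$
Let $\Phi_i$ consist of the triples in $U_i$ that have at least two vertices in a common class. Then $f(\Phi_i)\le mM$. Indeed, order each class, and for each $v\in U_i$ take the box whose parts are the earlier vertices in the class of $v$, the singleton $\{v\}$, and the rest of $U_i$.

We claim that the $(2k+1)$-graphs
\begin{equation}\label{eq_families}
H_\alpha\times(V\setminus U_\alpha)\qquad\text{and}\qquad\Phi_i\times H'_\beta\quad(i\notin\beta)
\end{equation}
are pairwise disjoint. An edge of $H_\alpha\times(V\setminus U_\alpha)$, or of $H'_\beta$, has either at most two vertices in each zone or at most one in each class, and so contains no triple from any $\Phi_i$. Hence the two kinds of hypergraph in \eqref{eq_families} do not meet, and an edge of $\Phi_i\times H'_\beta$ determines $i$ and then $\beta$.

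Now suppose that $X\cup\{v\}=X'\cup\{v'\}$, where $\alpha\ne\alpha'$, $X\in H_\alpha$, $v\notin U_\alpha$, $X'\in H_{\alpha'}$ and $v'\notin U_{\alpha'}$. As $X\ne X'$, we have $v'\in X$ and $X\setminus\{v'\}\subset U_{\alpha'}$. So $v'$ is the only vertex of $X$ in its zone, whence $X\notin K_\alpha$. Similarly $X'\notin K_{\alpha'}$. Thus $X$ and $X'$ lie in spread cells with $2k-1>k$ common classes, contradicting (b). This proves the claim.

The $(2k+1)$-sets not covered by \eqref{eq_families} form a union of cells. The cells with at least three odd intersection sizes cost $O(M^{k-1})$ in total, as $M\to\infty$. Every other cell has exactly one odd intersection size. Reducing this size by one gives an even cell of $2k$-sets, which we call its \emph{core}.

Such a cell is covered by \eqref{eq_families} if and only if its core lies in some $K_\alpha$. Indeed, the cells with such a core are exactly the cells of the hypergraphs $K_\alpha\times(V\setminus U_\alpha)$ and $\Phi_i\times K_\beta$, and all other cells in \eqref{eq_families} have at least $2k-2>1$ odd intersection sizes. At most $L^{k-1}m^k$ cores remain. The cells with a given core cost at most $(k+1)M^k$ together: there are at most $k$ in which the odd class is a class of the core, and the union of the others is the product of the core with a set of vertices. Hence
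$$f_{2k+1}(n)\le\binom Lk\big(c_{2k}+kc_{2k-2}+(k+1)\varepsilon\big)(mM)^k+\frac{(k+1)n^k}{L}+O(M^{k-1}),$$
and we finish as in Proposition~\ref{prop_reduce}.
\end{proof}

The upper bound equals $\frac37$ when $k=4$, and it decreases with $k$. So Theorems~\ref{thm_main} and~\ref{thm_odd} have the following consequence.

\begin{corollary}
We have $c_r=2^{-r+O(\log r)}$, and $c_r\le\frac37$ for all $r\ge8$.
\end{corollary}

\section{Remarks and open problems}\label{sec6}

Let $g_k(n)$ be the least number of products of $k$ complete bipartite graphs that partition $E(K_n)^k$. Leader, Mili\'cevi\'c and Tan~\cite{lmt} showed that $g_2(n)/n^2$ lies asymptotically between $\frac12$ and $\frac{14}{15}$, and asked whether it tends to $\frac45$. Once again it is the lower bound that is correct.

\begin{thm}
For every fixed $k\ge2$ we have $g_k(n)=(2^{1-k}+o(1))n^k$.
\end{thm}
\begin{proof}
In Section~\ref{sec4}, let $\cS$ consist of the $2^{k-1}$ splits that separate $2t-1$ from $2t$ for every $t$. Then $\{a_t,b_t\}=\{2t-1,2t\}$, so the shared boxes lie in $K_\alpha$ and $H_\alpha=K_\alpha$. Each part of a non-empty box in $K_\alpha$ must lie within one zone, so such a box is a product of $k$ complete bipartite graphs. The proof of Proposition~\ref{prop_attain} therefore gives $g_k(mM)\le(2^{1-k}+\varepsilon)(mM)^k$ for a fixed $m$ and all large $M$. As $g_k$ is increasing, the upper bound follows.

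For the lower bound we extend the argument given for $k=2$ in~\cite{lmt}. Consider the graph on $[n]^k$ in which two vertices are adjacent if they differ in every coordinate. Each product in a partition of $E(K_n)^k$ gives $2^{k-1}$ complete bipartite subgraphs of this graph, and these partition its edges. Its adjacency matrix is the $k$th tensor power of that of $K_n$, and so has the eigenvalue $(-1)^k$ at least $(n-1)^k$ times. The cost of a graph is at least its number of positive eigenvalues, and also at least its number of negative eigenvalues~\cite{graham1,graham2}. Hence $2^{k-1}g_k(n)\ge(n-1)^k$.
\end{proof}

Next we consider parity. The \emph{odd cover number} $b_r(n)$ is the least number of boxes whose sum modulo $2$ is $K_n^{(r)}$. Buchanan, Clifton, Culver, Nie, O'Neill, Rombach and Yin~\cite{buchanan} proved that $b_2(n)\le(n+3)/2$, and asked whether $b_r(n)<f_r(n)$ in higher uniformities as well. Leader and Tan~\cite{lt2} confirmed this for $r=3,4$ and large $n$. Our construction confirms it for every even $r$ and large $n$, and gives the asymptotics.

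\begin{thm}
For every fixed $k\ge2$ we have $b_{2k}(n)=\big(1/\binom{2k}{k}+o(1)\big)\binom nk$.
\end{thm}
\begin{proof}
By Wilson's formula~\cite{wilson} for the ranks of inclusion matrices, the disjointness matrix of the $k$-subsets of $[n]$ has rank at least $\binom nk-\binom n{k-1}$ over $\F_2$ when $n\ge 2k$. An odd cover writes this matrix as a sum of matrices of rank at most $\binom{2k}{k}$, one for each box. This gives the lower bound.

For the upper bound we use Section~\ref{sec4}, with all splits. Given a bundle, a split $\sigma$ and two distinct types $e,e'$, let $X_{\sigma,e,e'}$ be the union over $\gamma$ of the sets $F_1^=\times Q\subset D(\gamma)$ for the corresponding constant pattern. Remove all of these from $K_\alpha$. What remains consists of the patches, some mixed cells (each a single box), the sets $\cC^*$ of Proposition~\ref{prop_rest}, and the edges of shared boxes in cells with a non-constant pattern. The last of these cost at most $M^k/N$ per cell, by the blow-up argument used for $Z(\gamma)$. So, with the parameters chosen as in Proposition~\ref{prop_attain}, what remains costs at most $\varepsilon(mM)^k$.

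To cover the sets $X_{\sigma,e,e'}$ of a bundle, take an odd cover of the complete graph on $[T]$ by at most $(T+3)/2$ complete bipartite graphs. Let one of them have parts $E$ and $E'$. Let $I$ index the $k^2(2T-1)$ entries of $\gamma$, and let $J'$ be the set of functions $\cS\to I$. Taking $N$ to be a large $|I|^{R-1}$th power, we may write $A=A_0^{|I|^{R-1}}$ with $|A_0|$ as large as we like. Each $\sigma$ now reads $x\in A_0^{J'}$ bijectively as an element $\gamma\in\Gamma$, whose entry indexed by $i$ lists the $x_j$ with $j(\sigma)=i$. For each $x$ and each choice of points $w_1,\dots,w_k$, form a box from the table in Section~\ref{sec4}, with `$e\in E$' in place of `$e=h$' and `$e\in E'$' in place of `$e<h$'.

Consider the sum modulo $2$ of these $M^k$ boxes within one of the cells that they meet. If the cell has a constant pattern, we get the relevant $X_{\sigma,e,e'}$ with $e\in E$ and $e'\in E'$. We claim that in any other cell some $x_j$ affects at most one part. If all its classes have the same split, this follows from Proposition~\ref{prop_types}. If not, then each split has fewer than $2k$ classes in the cell, and at most one split has a full side, as in the proof of Proposition~\ref{prop_split}.

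For a split $\sigma$ with a full side, each of its classes sees a fraction $1/k$ of the entries, so some entry $j(\sigma)$ is seen by at most one of them. For any other $\sigma$, some entry $j(\sigma)$ is seen by none of its classes. Indeed, if $\sigma$ has no class in some zone $U_t$ then we take a $(t,t)$ entry. Otherwise it has exactly one class in some zone $U_u$, of type $e$ say. As no side of $\sigma$ is full, some $V_{\sigma,e,t}$ is not a class of the cell, and we take the $(u,t)$ entry of $\gamma^e$. The resulting $j\in J'$ proves the claim.

Summing over $x_j$ first, we see that the contribution of such a cell can be cancelled with $M^k/|A_0|$ boxes, which is negligible. So $K_\alpha$ has an odd cover of size at most
$$\left(\frac{T+3}{2RT}+2\varepsilon\right)(mM)^k.$$
Since $2R=\binom{2k}{k}$ and $T$ may be taken arbitrarily large, the result follows as in Propositions~\ref{prop_attain} and~\ref{prop_reduce}, with $K_\alpha$ in place of $H_\alpha$.
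\end{proof}

Finally, we return to partitions for odd $r$. The loss in Theorem~\ref{thm_odd} arises because we pay separately for each of the $k$ zones that could contain three vertices. We have not found a way to make one box serve all of these zones and all of the splits at the same time.

\begin{question}
Is $c_{2k+1}=c_{2k}$ for every $k$? If not, is the ratio $c_{2k+1}/c_{2k}$ at least bounded?
\end{question}

Since $c_2=c_3=1$, there are now just two values of $r$ for which we do not know whether the upper bound in \eqref{eq_alon} is asymptotically sharp. The first was already singled out in~\cite{lmt}.

\begin{question}
Is $c_5<1$? Is $c_7<1$?
\end{question}

\end{document}
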